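\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\DC}{{\rm DC}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Sharp regularity for absolutely continuous spectrum]{The sharp regularity for absolutely continuous spectrum of quasi-periodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

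\begin{abstract}
We show that a quasi-periodic Schr\"odinger operator whose frequency is Diophantine of exponent $\tau$ has purely absolutely continuous spectrum at every phase, provided the potential is small in the Sobolev space of order $2\tau$. The earlier requirement was smallness in $C^k$ with $k>35\tau+2$. We also show that $2\tau$ is the exact threshold: smallness in $C^k$, $k$ real, suffices for all such frequencies if and only if $k>2\tau$, or $k=2\tau$ is an integer.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about the operator
\begin{equation}
(H_{V,\alpha,\theta}x)_n=x_{n+1}+x_{n-1}+V(\theta+n\alpha)x_n
\end{equation}
on $\ell^2(\Z)$. The phase $\theta$ lies in $\T^d=\R^d/(2\pi\Z)^d$, the potential $V:\T^d\to\R$ is continuous, and the frequency $\alpha\in\R^d$ is always such that $2\pi,\alpha_1,\dots,\alpha_d$ are rationally independent. For $V=0$ the spectrum is purely absolutely continuous. We determine how many derivatives of $V$ have to be small for this to persist.

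Write $|t|_\T={\rm dist}(t,2\pi\Z)$ and $|n|=\sum|n_i|$. For $0<\kappa\le1$ and $\tau\ge d$ let
$$
\DC(\kappa,\tau)=\{\alpha\in\R^d:\ |\la n,\alpha\ra|_\T>\kappa|n|^{-\tau}\ \text{ for all } n\in\Z^d\setminus\{0\}\}.
$$
For real $k>0$, let $W^k$ be the Sobolev space with norm
$$
\|V\|_{W^k}^2=\sum_{n\in\Z^d}(1+|n|)^{2k}|\hat V(n)|^2 .
$$
If $k\notin\N$, then $C^k$ denotes the H\"older space. Our main result is the following.

\begin{Theorem}\label{main}
There is $\epsilon_*=\epsilon_*(\tau,d)>0$ with the following property. If $\alpha\in\DC(\kappa,\tau)$ and $\|V\|_{W^{2\tau}}\le\epsilon_*\kappa^2$, then $H_{V,\alpha,\theta}$ has purely absolutely continuous spectrum for every $\theta$, and the integrated density of states is $\frac12$-H\"older continuous.
\end{Theorem}

\begin{Remark}
Cai \cite{Cai} obtained the first conclusion for $V$ small in $C^k$ with $k>35\tau+2$, and the second with $k>17\tau+2$. For $d=1$ and almost every frequency, Theorem \ref{main} replaces $C^{38}$ by $C^{k}$ with any $k>2$. For the golden mean, $C^2$ is enough.
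\end{Remark}

With fewer derivatives the conclusion fails, and it fails at every phase.

\begin{Theorem}\label{counter}
Let $k>0$ and suppose that
$$
\liminf_{|n|\to\infty}|n|^{k/2}(\ln|n|)\,|\la n,\alpha\ra|_\T=0.
$$
Then there are real analytic potentials $V$, arbitrarily small in both $C^k$ and $W^k$, such that $H_{V,\alpha,\theta}$ has a nontrivial singular part for every $\theta$.
\end{Theorem}

Call a function space $X$ \emph{sufficient for $\tau$} if for each $\alpha\in\bigcup_\kappa\DC(\kappa,\tau)$, all potentials of small enough $X$-norm give purely absolutely continuous spectrum at every phase. A further construction at the H\"older endpoint completes the classification.

\begin{Theorem}\label{class}
Let $d\ge1$, and let $\tau\ge d$ and $k>0$ be real.
\begin{enumerate}
\item $W^k$ is sufficient for $\tau$ if and only if $k\ge2\tau$.
\item $C^k$ is sufficient for $\tau$ if and only if $k>2\tau$ or $k=2\tau\in\N$.
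\end{enumerate}
\end{Theorem}

\begin{Remark}
The negative statements concern smallness in norm. We do not construct a single $V$ such that $\lambda V$ is a counterexample along a sequence $\lambda\to0$.
\end{Remark}

For small analytic potentials and Diophantine frequencies, absolutely continuous spectrum was found by Dinaburg and Sinai \cite{DS}, and Eliasson \cite{Eli} excluded singular spectrum. When $d=1$, the analytic smallness condition can be taken independent of the frequency \cite{AJ,A}.

In finite smoothness, almost reducibility was proved by Chavaudret \cite{Ch} and made quantitative by Cai, Chavaudret, You and Zhou \cite{CCYZ}. The theorem of \cite{Cai} rests on a refinement of their scheme, and we know of no later improvement of its threshold. Cai, Lv and Wang \cite{CLW} proved reducibility for $k>14\tau+2$ under a condition on the rotation number; see \cite{CGH} for a recent account. Wang and You \cite{WY} obtained purely absolutely continuous spectrum for certain nowhere differentiable potentials. They use a different arithmetic condition, and their Fourier algebras contain no ball of $C^k$.

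In the other direction, generic continuous potentials have no absolutely continuous spectrum \cite{AD}. Gevrey counterexamples to the non-perturbative theory were announced by Avila and Krikorian (see the bibliography of \cite{AFK}); we have not seen that work.

We now describe the proofs, which use the Schr\"odinger cocycle
$$
S(\theta)=S_E^V(\theta)=\begin{pmatrix}E-V(\theta)&-1\\1&0\end{pmatrix}.
$$
At Fourier scale $K$ the small divisors have size at least $\gamma\approx K^{-\tau}$. We keep the conjugacy at size $\gamma^{-1/2}$, so a piece of the potential can be absorbed when it is small compared with $\gamma^2$. This explains the exponent $2\tau$. To reach it exactly, we use trigonometric polynomials as conjugacies and estimate them in $L^8$. In that norm the first order losses vanish by orthogonality, and only a sum of squares remains.

For the spectral part we prove a lower bound on the mean square of every solution. It shows that each spectral measure is almost Lipschitz as a function of the rotation number. This allows us to discard the energies at which resonances are frequent.

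Several ingredients come from earlier work. Resonances are removed by rotations as in \cite{MP,Eli}. Lemma \ref{coh} uses R\"ussmann's observation \cite{Ru} that small divisors are well separated. The combination of subordinacy theory with the Borel--Cantelli lemma follows \cite{A,Cai}. Sobolev norms at critical regularity, and counterexamples made by prescribing the invariant object, appear in Herman's work on invariant curves \cite{He}. Section \ref{sec5} also uses complexification of the phase \cite{He2,Ag} and narrow peaks of the kind studied in \cite{BK,WXYZZ}.

\section{Preliminaries}
For a $2\times2$ matrix $X$, we denote by $\|X\|$ the operator norm, by $|X|$ the Hilbert--Schmidt norm, by $\adj X$ the adjugate, and by $X^\circ=X-\frac12(\tr X)I$ the traceless part. We let $R_\phi$ be the rotation by $\phi$, and $\Pi=\diag(1,0)$.

Integrals over tori are normalized. For $p<\infty$, $\|F\|_p$ is the $L^p$ norm of $|F|$, and $\|F\|_\infty=\sup\|F\|$. We write $F^\pm=F(\cdot\pm\alpha)$. A trigonometric polynomial has \emph{order} at most $K$ if its frequencies satisfy $|n|\le K$. Conjugacies may have half-integer frequencies, and are then defined on $2\T^d=\R^d/(4\pi\Z)^d$.

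\subsection{Cocycles and spectral measures}
The iterates of a cocycle $\cA$ are $\cA_n(\theta)=\cA(\theta+(n-1)\alpha)\cdots\cA(\theta)$. The spectrum $\Sigma$ of $H_\theta=H_{V,\alpha,\theta}$ is independent of $\theta$. By Johnson's theorem \cite{Jo}, $E\notin\Sigma$ if $\|S_n(\theta)\|$ grows exponentially, uniformly in $\theta$.

Let $\mathbf M_\theta$ be the real $2\times2$ matrix spectral measure of the pair $(\delta_0,\delta_{-1})$, and let $\mu_\theta=\tr\mathbf M_\theta$. Since $\delta_{n+1}=(H_\theta-V(\theta+n\alpha))\delta_n-\delta_{n-1}$, this pair is cyclic and
\begin{equation}\label{shift}
d\mathbf M_{\theta+n\alpha}(E)=S_n(\theta)\,d\mathbf M_\theta(E)\,S_n(\theta)^T .
\end{equation}
The integrated density of states $N$ is the distribution function of $\frac12\int\mu_\theta\,d\theta$.

\subsection{Rotation number and degree}
A continuous cocycle $\cA$ with positive determinant, homotopic to a constant, has a fibered rotation number $\rho(\cA)\in\R/2\pi\Z$ \cite{JM,He2}. It is the mean angle by which $\cA$ turns a vector. If $\|X-R_\phi\|\le\frac12$, the angle between $Xu$ and $R_\phi u$ is at most $2\|X-R_\phi\|$. Hence
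\begin{equation}\label{rot1}
|\rho(\cA)-\phi|_\T\le2\int\|\cA-R_\phi\|\qquad\text{if }\|\cA-R_\phi\|_\infty\le\tfrac12 .
\end{equation}
A map $B:2\T^d\to GL^+(2,\R)$ has degree $m$ if it is homotopic to $R_{\la m,\theta\ra/2}$. In that case
\begin{equation}\label{rot2}
\rho\big((B^+)^{-1}\cA B\big)=\rho(\cA)-\tfrac12\la m,\alpha\ra .
\end{equation}
The rotation number of $S_E^V$ has a representative $\rho(E)\in[0,\pi]$, and $N(E)=1-\rho(E)/\pi$.

\subsection{Trigonometric approximation}
Until the end of Section \ref{sec4} we assume the hypotheses of Theorem \ref{main}. Fix a large absolute constant $M$ ($M=10^{1000}$ will do), and set
$$
K_j=M^j,\qquad \gamma_j=\frac{\kappa}{100\,(4K_j)^\tau},\qquad \Lambda=M^\tau=\frac{\gamma_j}{\gamma_{j+1}},\qquad T_j=\lfloor\gamma_j^{-1}\rfloor .
$$
By the Diophantine condition,
\begin{equation}\label{sep}
\text{the points }\la n,\alpha\ra,\ |n|\le2K_j,\text{ are $100\gamma_j$-separated in }\T .
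\end{equation}
Unless stated otherwise, $C$ and $c$ are positive constants depending only on $\tau$ and $d$. The number $\epsilon_*$ is chosen last.

Let $V^{(0)}=0$. For $j\ge1$, let $V^{(j)}$ be the Fourier truncation of $V$ to $|n|\le K_j/2$. Put
$$
S^{(j)}=S_E^{V^{(j)}},\quad v_j=V^{(j)}-V^{(j-1)},\quad a_j=\gamma_j^{-2}\|v_j\|_2,\quad \epsilon_j=\sum_{i\ge1}2^{-|i-j|}a_i .
$$
Since $\sum a_j^2\le C\kappa^{-4}\|V\|^2_{W^{2\tau}}$, we have
\begin{equation}\label{env}
a_j\le\epsilon_j,\qquad \epsilon_{j\pm1}\le2\epsilon_j,\qquad \sum_{j\ge0}\epsilon_j^2\le C\epsilon_*^2 .
\end{equation}
Since $2\tau>1+d/2$, the series $\sum v_j$ converges in $C^1$, and $\|V\|_{C^1}\le C\epsilon_*\kappa^2$.

\section{Dynamical estimates: almost reducibility}

\subsection{Notations and linear estimates}
The first lemma converts $L^1$ bounds into bounds along every orbit.

\begin{Lemma}\label{sample}
If $G$ is a scalar or matrix trigonometric polynomial on $\T^d$ of order at most $K_j$, then for all $\theta$,
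$$
\sum_{n=0}^{T_j}\|G(\theta+n\alpha)\|\le C\gamma_j^{-1}\|G\|_1 .
$$
In particular, $\|G\|_\infty\le C\gamma_j^{-1}\|G\|_1$.
\end{Lemma}

\begin{proof}
Let $\mathcal F_K$ be the Fej\'er kernel, and take $K=K_j$. Convolution with $\prod_i(2\mathcal F_{2K}-\mathcal F_K)(\theta_i)$ fixes $G$. So pointwise
$$
\|G\|\le g:=\|G\|*\prod_i(2\mathcal F_{2K}+\mathcal F_K)(\theta_i).
$$
The function $g$ has order at most $2dK$, and $\int g\le3^d\|G\|_1$.

Put $\gamma=\kappa(2dK)^{-\tau}$ and $\varpi_n=\big(\frac{\sin(\gamma n/2)}{\gamma n/2}\big)^2$. Then $\sum_n\varpi_ne^{int}=\frac{2\pi}\gamma(1-|t|_\T/\gamma)_+$. This vanishes at $t=\la l,\alpha\ra$ for $0<|l|\le2dK$, so
$$
\sum_n\varpi_n\,g(\theta+n\alpha)=\frac{2\pi}\gamma\int g .
$$
It remains to note that $\varpi_n\ge\frac12$ for $|n|\le1/\gamma$, and that $\gamma$ is comparable with $\gamma_j$.
\end{proof}

At scale $j$, the constant part $A\in SL(2,\R)$ of our cocycle will carry one of two labels:
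\begin{itemize}
\item \emph{elliptic}, which requires that $A$ be a rotation;
\item \emph{parabolic}, which requires only that $\|A^\circ\|\le2\gamma_j$.
\end{itemize}
In the second case $A$ is within $3\gamma_j$ of $I$ or $-I$.

\begin{Lemma}\label{coh}
Let $A$ be elliptic or parabolic at scale $j$. Let $G$ be a real matrix trigonometric polynomial on $\T^d$ of order at most $K_j$. There are $n_*\in\Z^d$ with $|n_*|\le K_j$ and a real trigonometric polynomial $Y$ on $\T^d$ of order at most $K_j$ such that, with $Q=R_{\la n_*,\theta\ra/2}$ and $G_*=\int Q^{-1}GQ$,
$$
A^{-1}Y^+A-Y=G-QG_*Q^{-1},\qquad \int\tr Y=0,\qquad \|Y\|_\infty\le C\gamma_j^{-1}\|G\|_{4/3}.
$$
In the parabolic case $n_*=0$, the map $G\mapsto Y$ is linear, and every frequency of $Y$ is a nonzero frequency of $G$.
\end{Lemma}

\begin{proof}
In the parabolic case $\|A^{-1}XA-X\|\le5\gamma_j\|X\|$. By \eqref{sep}, for $0<|n|\le K_j$ the map $X\mapsto e^{i\la n,\alpha\ra}A^{-1}XA-X$ has an inverse of norm at most $2/|\la n,\alpha\ra|_\T$. This determines $\hat Y(n)$, and we set $\hat Y(0)=0$.

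In the elliptic case let $A=R_\phi$. Represent a real matrix as a map $z\mapsto pz+q\bar z$ of $\C$. Then $X\mapsto R_\phi^{-1}XR_\phi$ becomes $(p,q)\mapsto(p,e^{-2i\phi}q)$. Let $n_*$ minimize $|\la n,\alpha\ra-2\phi|_\T$ over $|n|\le K_j$. The term $QG_*Q^{-1}$ consists of the mode $0$ of $p$ and the mode $n_*$ of $q$. We obtain $Y$ by dividing the other modes by $e^{i\la n,\alpha\ra}-1$ and $e^{i(\la n,\alpha\ra-2\phi)}-1$ respectively.

In each family of divisors, the angles are $100\gamma_j$-separated and at distance at least $50\gamma_j$ from $0$. So the reciprocals of the divisors have $\ell^{4/3}$ norm at most $C\gamma_j^{-1}$. The estimate follows from H\"older's inequality and the Hausdorff--Young inequality $\|\hat G\|_{\ell^4}\le C\|G\|_{4/3}$.
\end{proof}

Let $\zeta(A)\ge0$ be the difference of the two singular values of $A^\circ$. It is a Lipschitz function of $A$, and it vanishes on rotations.

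\begin{Lemma}\label{bal}
Let $A'\in SL(2,\R)$, $\gamma>0$ and $\bar s\in[1,\infty]$. Put $\Delta=\det A'^\circ$, $b=\|A'^\circ\|$, and
$$
s=\begin{cases}b/\sqrt{|\Delta|},&|\Delta|\ge\gamma^2,\\ \min\{\bar s,\max\{1,b/\gamma\}\},&|\Delta|<\gamma^2.\end{cases}
$$
There is a rotation $O$ such that, with $P=O\diag(s^{1/2},s^{-1/2})$ and $A''=P^{-1}A'P$:
\begin{enumerate}
\item[(a)] $1\le s\le1+\zeta(A')/\gamma$ and $\zeta(A'')\le\zeta(A')$.
\item[(b)] If $s>1$, the upper right entry of $A''$ has modulus at least $\gamma$.
\item[(c)] $A''$ is a rotation if $\Delta\ge\gamma^2$, and is symmetric if $\Delta\le-\gamma^2$.
\item[(d)] If $|\Delta|<\gamma^2$, then $\|A''^\circ\|\le\max\{\gamma,b/\bar s\}$. If also $s<\bar s$, then $\|A''^\circ\|\le\gamma$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose $O$ so that $O^{-1}A'^\circ O=\left(\begin{smallmatrix}0&b_1\\b_2&0\end{smallmatrix}\right)$ with $b=|b_1|\ge|b_2|$. Then $\Delta=-b_1b_2$, $\zeta(A')=b-|b_2|$, and $A''^\circ=\left(\begin{smallmatrix}0&b_1/s\\b_2s&0\end{smallmatrix}\right)$. This gives (c).

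If $s>1$, then $b/s\ge\max\{\gamma,\sqrt{|\Delta|}\}$. This gives (b), and shows that $b/s\ge|b_2|s$ in all cases. Hence $\|A''^\circ\|=b/s$, which gives (d). Finally, $\zeta(A'')=b/s-|b_2|s\le\zeta(A')$ and $(s-1)\gamma\le b-b/s\le\zeta(A')$.
\end{proof}

\subsection{The KAM step}
A \emph{reduction at scale $j$} is an identity
$$
S^{(j)}B=B^+A(I+F)
$$
with the following two properties.
\begin{itemize}
\item[(R1)] $B$ is a real trigonometric polynomial of order at most $2K_{j-1}$, with $\int\det B=1$ and $|\det B-1|\le\frac12$. Its degree $m$ satisfies $|m|\le2K_{j-1}$, and its frequencies lie in $\frac m2+\Z^d$.
\item[(R2)] $A\in SL(2,\R)$ is elliptic or parabolic at scale $j$.
\end{itemize}
We allow $D=\det B$ to vary so that $B$ can remain a polynomial. By (R1) alone,
\begin{equation}\label{G}
G:=D^+F=A^{-1}\adj(B^+)S^{(j)}B-D^+I
\end{equation}
is a trigonometric polynomial on $\T^d$ of order at most $4K_{j-1}+K_j/2\le K_j$.

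\begin{Proposition}\label{step}
Consider a reduction at scale $j$ with $\eta:=\gamma_j^{-1}\|F\|_{4/3}\le c$. Apply Lemma \ref{coh} to the polynomial \eqref{G}. There is a number $\nu=1+O(\eta^2)$ such that
$$
Z=\nu(I+Y)Q\qquad\text{and}\qquad A'=R_{-\la n_*,\alpha\ra/2}\,A\exp(G_*^\circ)
$$
satisfy $S^{(j)}BZ=(BZ)^+A'(I+F')$, with
$$
\|Y\|_\infty\le C\eta,\qquad\|G_*\|\le C\gamma_j\eta,\qquad\|F'\|_{4/3}\le C\gamma_j\eta^2 .
$$
Moreover, $BZ$ satisfies {\rm(R1)} at scale $j+1$, with degree $m+n_*$.
\end{Proposition}

\begin{proof}
We have $\|G\|_{4/3}\le2\gamma_j\eta$, which gives the bounds on $Y$ and $G_*$. Lemma \ref{sample} gives $\|G\|_\infty+\|F\|_\infty\le C\eta$. Taking determinants in the reduction, we get
$$
D-D^+=\tr G+D^+\det F,\qquad\text{where }\|D^+\det F\|_{4/3}\le C\gamma_j\eta^2 .
$$
Integrating gives $|\tr G_*|\le C\gamma_j\eta^2$. Since $D-1$ has mean zero, the parabolic case of Lemma \ref{coh} with $A=I$ gives $\|D-1\|_\infty\le C\eta$. Hence $\|F-G\|_{4/3}\le C\gamma_j\eta^2$.

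Let $\tilde Y=A^{-1}Y^+A=Y+G-QG_*Q^{-1}$. Then
\begin{align*}
(I+Y^+)^{-1}A(I+F)(I+Y)&=A\big[I+(I+\tilde Y)^{-1}(QG_*Q^{-1}+F-G+FY)\big]\\
&=A\big[I+QG_*Q^{-1}+\mathcal R\big],
\end{align*}
with $\|\mathcal R\|_{4/3}\le C\gamma_j\eta^2$. As $Q$ commutes with $A$, conjugating by $Q$ gives
$$
R_{-\la n_*,\alpha\ra/2}\,A\,(I+G_*+Q^{-1}\mathcal RQ).
$$
Since $I+G_*=\exp(G_*^\circ)+O(\gamma_j\eta^2)$, the bound on $F'$ follows.

Finally,
$$
\int D\det(I+Y)=1+\int(D-1)\tr Y+\int D\det Y=1+O(\eta^2).
$$
We choose $\nu>0$ so that $\int\det(BZ)=1$. Then $|\det(BZ)-1|\le C\eta\le\frac12$. The order of $BZ$ is at most $2K_{j-1}+\frac32K_j\le2K_j$, and $|m+n_*|\le2K_j$.
\end{proof}

\subsection{Almost reducibility at the critical regularity}
Fix $E\in\Sigma$. Given a reduction $(B_j,A_j,F_j)$ at scale $j$, Proposition \ref{step} provides $G_j,Y_j,Z_j,A_j',F_j'$. Apply Lemma \ref{bal} to $A_j'$ with $\gamma=\gamma_{j+1}$ and $\bar s=\Lambda$. It provides $\Delta_j,s_j,P_j$, and we set
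\begin{gather}
B_{j+1}=B_jZ_jP_j,\qquad A_{j+1}=P_j^{-1}A_j'P_j,\notag\\
F_{j+1}=P_j^{-1}F_j'P_j-v_{j+1}A_{j+1}^{-1}(B_{j+1}^+)^{-1}\Pi B_{j+1}.\label{newF}
\end{gather}
Then $S^{(j+1)}B_{j+1}=B_{j+1}^+A_{j+1}(I+F_{j+1})$. The index $j+1$ is labelled elliptic if $\Delta_j\ge\gamma_{j+1}^2$, and parabolic if $|\Delta_j|<\gamma_{j+1}^2$. We write
$$
m_j=\deg B_j,\quad e_j=\gamma_j^{-1}\|F_j\|_{4/3},\quad w_j=\gamma_j^{1/2}\|B_j\|_8,\quad \cA^{(j)}=(B_j^+)^{-1}SB_j .
$$

\begin{Theorem}\label{AR}
For every $E\in\Sigma$ this procedure, started from a suitable constant $B_0$, gives reductions at all scales $j\ge0$. They satisfy
\begin{equation}\label{ind}
e_j\le C_1\epsilon_j,\qquad w_j\le7,\qquad w_j\le3\ \text{ if $j$ is parabolic},
\end{equation}
where $C_1=C_1(\tau,d)$. Moreover, for all $\theta$,
\begin{equation}\label{window}
\sum_{n=0}^{T_j}\|\cA^{(j)}(\theta+n\alpha)-A_j\|\le C\epsilon_j .
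\end{equation}
\end{Theorem}

\begin{proof}
We begin by noting that \eqref{window} follows from (R1), the bound $\|A_j\|\le C$, and the first two bounds in \eqref{ind}. Indeed,
$$
(\det B_j^+)(\cA^{(j)}-A_j)=A_jG_j-\sum_{i>j}v_i\adj(B_j^+)\Pi B_j .
$$
The $i$-th summand has order at most $K_i$ and $L^1$ norm at most $C\gamma_i^2a_i\gamma_j^{-1}$. We apply Lemma \ref{sample} to it at scale $i$, using $T_j\le T_i$. The sum in \eqref{window} is then at most $Ce_j+C\sum_{i>j}\Lambda^{j-i}a_i\le C\epsilon_j$. Expanding the product, we also get
\begin{equation}\label{iter}
\|\cA^{(j)}_n-A_j^n\|_\infty\le C\epsilon_j\|A_j\|^n\qquad(0\le n\le T_j).
\end{equation}

\textbf{First step.} We have $|E|\le2+\|V\|_\infty\le2+\gamma_0^2/2$. So the traceless part of the constant matrix $S^{(0)}$ has norm at most $3$ and determinant $1-E^2/4>-\gamma_0^2$. Apply Lemma \ref{bal} to $S^{(0)}$ with $\gamma=\gamma_0$ and $\bar s=\infty$. Take $B_0=P$, $A_0=A''$, $F_0=0$, and label the index $0$ by the same rule as above. Since $s\le3/\gamma_0$, we have $w_0\le2$. If $0$ is parabolic, then $\|A_0^\circ\|\le\gamma_0$.

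\textbf{Induction step.} Suppose the assertions hold up to $j$. By Proposition \ref{step}, $B_{j+1}$ satisfies (R1). The proposition and Lemma \ref{bal}(a) give
\begin{equation}\label{zeta}
\zeta(A_{j+1})\le\zeta(A_j')\le\zeta(A_j)+C\gamma_je_j,\qquad s_j\le1+\zeta(A_j')/\gamma_{j+1}.
\end{equation}
Therefore
\begin{equation}\label{sj}
s_j\le\begin{cases}2,&j\text{ elliptic},\\4\Lambda,&j\text{ parabolic},\end{cases}
\qquad\text{and}\qquad\|Z_j^{\pm1}\|_\infty\le1+Ce_j\le2 .
\end{equation}
Now $w_{j+1}\le(1+Ce_j)(s_j/\Lambda)^{1/2}w_j$. So $w_{j+1}\le7$ in all cases, and $w_{j+1}\le2$ if $j$ is elliptic. H\"older's inequality in \eqref{newF}, with $\frac34=\frac12+\frac18+\frac18$, gives
\begin{equation}\label{rec}
e_{j+1}\le C_0\,(e_j^2+w_{j+1}^2a_{j+1}),
\end{equation}
where $C_0$ does not depend on $C_1$. Take $C_1=50C_0$. For small $\epsilon_*$, \eqref{env} then gives $e_{j+1}\le C_1\epsilon_{j+1}$. In particular, \eqref{window} and \eqref{iter} hold at scale $j+1$.

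\begin{Claim}
We have $\Delta_j>-\gamma_{j+1}^2$, so the index $j+1$ receives a label.
\end{Claim}

Otherwise $A_{j+1}$ is symmetric. Its eigenvalues have moduli $e^{\pm\lambda}$, where $\sinh\lambda=\sqrt{|\Delta_j|}\ge\gamma_{j+1}$. Also $e^\lambda\le\|A_j'\|\le1+4\gamma_j$. So $\frac12\le\lambda T\le4\Lambda$ for $T=T_{j+1}$, and \eqref{iter} gives $\|\cA_T^{(j+1)}-A_{j+1}^T\|_\infty\le C\epsilon_*$.

Use orthonormal eigencoordinates $(x,y)$ for $A_{j+1}$, with $x$ expanding. For every $\theta$, the matrix $\cA_T^{(j+1)}(\theta)$ preserves the cone $|y|\le|x|$ and multiplies $|x|$ there by at least $\frac32$. Thus $\|S_n\|$ grows uniformly exponentially. This contradicts $E\in\Sigma$ and proves the claim.

\begin{Claim}\label{orth}
If $2\le l\le j$ and the indices $l-2,l-1,l$ are parabolic, then
$$
\Big\|\int G_l\Big\|\le C\gamma_l\epsilon_l^2,\qquad \gamma_l^4\|B_l(I+Y_l)\|_8^8\le w_l^8+C\epsilon_l^2 .
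$$
\end{Claim}

Let $\bar B=B_{l-2}P_{l-2}P_{l-1}$, which has order at most $2K_{l-3}$. Since $Q=I$ at parabolic indices, $Z_{l-2}$ and $Z_{l-1}$ are uniformly within $C\epsilon_l$ of $I$. Hence
$$
\|B_l-\bar B\|_8\le C\epsilon_l\gamma_l^{-1/2},\qquad\|\bar B\|_8\le C\gamma_l^{-1/2}.
$$
Put $\bar G=-v_lA_l^{-1}\adj(\bar B^+)\Pi\bar B$. By \eqref{newF} and \eqref{env},
$$
\|G_l-\bar G\|_{4/3}\le C\gamma_l(e_{l-1}^2+a_l\epsilon_l)\le C\gamma_l\epsilon_l^2 .
$$
The frequencies $n$ of $\bar G$ satisfy
$$
K_l\ge|n|>\tfrac12K_{l-1}-4K_{l-3}>16K_{l-3}.
$$
So $\int\bar G=0$, which gives the first bound.

Let $\bar Y$ be the solution given by Lemma \ref{coh} for $A_l$ and $\bar G$. Then $\|Y_l-\bar Y\|_\infty\le C\epsilon_l^2$. For $\|Y\|\le1$ we have the pointwise inequality
$$
|B(I+Y)|^8\le|B|^8+8|B|^6\tr(B^TBY)+C|B|^8\|Y\|^2 .
$$
Integrate it with $(B,Y)=(B_l,Y_l)$. Replacing this pair by $(\bar B,\bar Y)$ changes the integral of the middle term by at most $C\gamma_l^{-4}\epsilon_l^2$. After the replacement that integral is zero, because $|\bar B|^6\bar B^T\bar B$ has order at most $16K_{l-3}$ and $\bar Y$ has only higher frequencies. This proves Claim \ref{orth}.

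\smallskip
If $j+1$ is elliptic, Lemma \ref{bal}(c) completes the induction. Otherwise let $i$ be the least index such that $i,\dots,j+1$ are all parabolic. Either $i=0$, or $i-1$ is elliptic and $s_{i-1}\le2<\Lambda$. In both cases $w_i\le2$ and $\|A_i^\circ\|\le\gamma_i$.

For $i\le l\le j$ we have $s_l\le\Lambda$. So Proposition \ref{step} and Lemma \ref{bal}(d) give
$$
w_{l+1}^8\le w_l^8+\eta_l,\qquad\frac{\|A_{l+1}^\circ\|}{\gamma_{l+1}}\le\max\Big\{1,\frac{\|A_l^\circ\|}{\gamma_l}+\eta_l\Big\},
$$
with $\eta_l=C\epsilon_l$. For $l\ge i+2$, Claim \ref{orth} allows $\eta_l=C\epsilon_l^2$. Hence $\sum\eta_l\le C\epsilon_*\le1$ by \eqref{env}. We conclude that $w_{j+1}\le3$ and $\|A_{j+1}^\circ\|\le2\gamma_{j+1}$.
\end{proof}

\subsection{Applications to the rotation number and the transfer matrices}
From here to the end of Section \ref{sec4}, new constants may also depend on $\kappa$. Since $\|A_j\|\le1+3\gamma_j$, \eqref{iter} gives, for $0\le n\le T_j$,
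\begin{equation}\label{close}
\|\cA_n^{(j)}-A_j^n\|_\infty\le\tfrac1{100},\qquad\|\cA_n^{(j)}\|_\infty\le21,\qquad\|(\cA_n^{(j)})^{-1}\|_\infty\le63 .
\end{equation}
By \eqref{sj},
\begin{equation}\label{Bsup}
\|B_j\|_\infty^2\le C\prod_{i<j}(1+Ce_i)^2s_i\le C\prod_{i<j}4s_i .
\end{equation}

\begin{Lemma}\label{rotation}
The function $\rho$ is $\frac12$-H\"older on $\R$. If $j$ is parabolic for $E\in\Sigma$, then $|2\rho(E)-\la m_j,\alpha\ra|_\T\le16\gamma_j$.
\end{Lemma}

\begin{proof}
Let $E\in\Sigma$. Choose $\phi_j$ with $\|A_j-R_{\phi_j}\|\le3\gamma_j$, taking $\phi_j\in\{0,\pi\}$ if $j$ is parabolic. Integrating \eqref{window} gives $\int\|\cA^{(j)}-A_j\|\le\gamma_j/2$.

Keep $B_j$ fixed and change $E$ to $E'$, where $|E'-E|\le c\gamma_j^2$. This adds the term $(E'-E)(B_j^+)^{-1}\Pi B_j$ to $\cA^{(j)}$. For small $c$, its $L^1$ norm is at most $\gamma_j/2$ by \eqref{ind}, and its supremum is at most $\frac14$ by Lemma \ref{sample}. So \eqref{rot1} and \eqref{rot2} give
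$$
|\rho(E')-\tfrac12\la m_j,\alpha\ra-\phi_j|_\T\le8\gamma_j .
$$
The case $E'=E$ gives the second assertion. We also get $|\rho(E')-\rho(E)|\le16\gamma_j$. As $\gamma_j$ is geometric, $|\rho(E')-\rho(E)|\le C|E'-E|^{1/2}$ for all $E\in\Sigma$ and $E'\in\R$. Since $\rho$ is locally constant off $\Sigma$, the first assertion follows.
\end{proof}

Let $p_j(E)$ be the number of parabolic indices in $\{0,\dots,j\}$.

\begin{Lemma}\label{bounded}
If $E\in\Sigma$ and $\sup_j(p_j(E)-j/10)<\infty$, then $\sup_n\|S_n\|_\infty<\infty$.
\end{Lemma}

\begin{proof}
In this proof constants may depend on $E$. By \eqref{sj} and \eqref{Bsup},
$$
w_j^2\le C16^j\Lambda^{p_j-j}\le C\Lambda^{-j/2}.
$$
Since $e_j\to0$, \eqref{rec} gives $e_{j+1}\le\Lambda^{-1}e_j+C\Lambda^{-j/2}$ for large $j$. Hence $e_j\le C\Lambda^{-j/2}$.

For large $j$, let $i\le j$ be the last elliptic index. Then $i\ge j-p_j\ge0.9j-C$ and $\zeta(A_i)=0$. By \eqref{zeta},
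$$
s_j-1\le C\gamma_{j+1}^{-1}\sum_{l=i}^j\gamma_le_l\le C\Lambda^{j-3i/2}\le C\Lambda^{-j/3}.
$$
The first product in \eqref{Bsup} therefore converges, so $B_j$ and $B_j^{-1}$ are bounded uniformly in $j$. Now use $S_n(\theta)=B_j(\theta+n\alpha)\cA_n^{(j)}(\theta)B_j(\theta)^{-1}$ and \eqref{close}, with $T_j\ge n$.
\end{proof}

The next lemma holds at every energy in the spectrum, however resonant.

\begin{Lemma}\label{lower}
For all $E\in\Sigma$, $\theta\in\T^d$, $u\in\R^2$ and $j\ge0$,
$$
\sum_{n=0}^{3T_j}|S_n(\theta)u|^2\ge c\,10^{-6j}\,T_j\,|u|^2 .
$$
\end{Lemma}

\begin{proof}
We first find integers $0\le t_i\le T_{i+1}$ such that
\begin{equation}\label{two}
|P_iz|^2+|P_i\cA^{(i+1)}_{t_i}(\theta)z|^2\ge10^{-4}s_i|z|^2\qquad\text{for all $\theta$ and }z\in\R^2 .
\end{equation}
If $s_i=1$, take $t_i=0$. Otherwise the upper right entry $b$ of $A_{i+1}$ satisfies $|b|\ge\gamma_{i+1}$. Write $|\tr A_{i+1}|=2\cos\phi$, where $\phi\in[0,\frac\pi2]$ or $\phi$ is imaginary. The upper right entry of $A_{i+1}^t$ has modulus $|b\sin(t\phi)/\sin\phi|$.

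If $i+1$ is elliptic, then $\sin\phi=|b|$, and we take $t_i=\lceil1/(2\phi)\rceil$. If $i+1$ is parabolic, then $|\sin\phi|=\sqrt{|\Delta_i|}<\gamma_{i+1}$. We then take $t_i=T_{i+1}$, so that $|\sin(t_i\phi)/\sin\phi|\ge t_i/2$. In both cases the modulus above is at least $\frac13$.

By \eqref{close}, the first row $(p,q)$ of $\cA_{t_i}^{(i+1)}(\theta)$ has $|p|\le21$ and $|q|\ge\frac14$. So $z_1^2+(pz_1+qz_2)^2\ge10^{-4}|z|^2$. Since $|P_iz|^2\ge s_iz_1^2$, this proves \eqref{two}.

Define
$$
\Gamma_j(\theta,u)=\sum_{\sigma\in\{0,1\}^j}|S_{\sigma_0t_0+\dots+\sigma_{j-1}t_{j-1}}(\theta)u|^2 .
$$
Then $\Gamma_{j+1}(\theta,u)=\Gamma_j(\theta,u)+\Gamma_j(\theta+t_j\alpha,S_{t_j}(\theta)u)$. If $z=B_{j+1}(\theta)^{-1}u$, then for every $t\ge0$,
$$
B_j(\theta+t\alpha)^{-1}S_t(\theta)u=Z_j(\theta+t\alpha)P_j\cA_t^{(j+1)}(\theta)z .
$$
Using this for $t=0$ and $t=t_j$, together with \eqref{two} and $\|Z_j^{-1}\|_\infty\le2$, we obtain by induction
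$$
\Gamma_j(\theta,u)\ge c\prod_{i<j}\frac{10^{-4}s_i}4\cdot|B_j(\theta)^{-1}u|^2 .
$$
For $0\le t<T_j$, \eqref{close} gives $|B_j(\theta+t\alpha)^{-1}S_t(\theta)u|\ge|u|/(63\|B_j\|_\infty)$. By \eqref{Bsup} the factors $s_i$ cancel, and
$$
\Gamma_j(\theta+t\alpha,S_t(\theta)u)\ge c\,(10^{-4}/16)^j|u|^2 .
$$
Sum over $0\le t<T_j$. Only terms $|S_n(\theta)u|^2$ with $n\le3T_j$ occur, each at most $2^j$ times.
\end{proof}

\section{Spectral application: absolutely continuous spectrum}\label{sec4}
We use the following consequence of subordinacy theory, in the form given in \cite{A}.

\begin{Theorem}[\cite{GP}]\label{gp}
For every $\theta$, the restriction of $\mu_\theta$ to the set of $E$ with $\sup_n\|S_n\|_\infty<\infty$ is absolutely continuous.
\end{Theorem}

The remaining energies will be controlled by the next estimate.

\begin{Proposition}\label{push}
For every $\theta$ and every interval $J$ of length $\delta\in(0,1]$, we have $\mu_\theta(\rho^{-1}(J))\le C\delta^{19/20}$.
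\end{Proposition}

\begin{proof}
Taking traces in \eqref{shift} and applying Lemma \ref{lower} gives an inequality between measures:
\begin{equation}\label{dom}
\mu_\theta\le C\,10^{6j}\,T_j^{-1}\sum_{n=0}^{3T_j}\mu_{\theta+n\alpha}.
\end{equation}
The set $U=\rho^{-1}(J)\cap[-3,3]$ is an interval, and $\Sigma\subset[-3,3]$. Choose $f$ with $1_U\le f\le1$, supported in the $\delta^2$-neighborhood of $U$, with $\|f\|_{C^3}\le C\delta^{-6}$. Put $g(\theta)=\int f\,d\mu_\theta$. By Lemma \ref{rotation},
$$
\int g=2\int f\,dN\le C\delta .
$$

Duhamel's formula gives $\|f(H_\theta)-f(H_{\theta'})\|\le C\|H_\theta-H_{\theta'}\|\int|t\hat f(t)|\,dt$. Since $V\in C^1$, the function $g$ is Lipschitz with constant $C\delta^{-6}$. Let $j$ be least with $K_j\ge\delta^{-7}$. By Jackson's theorem, $g$ is uniformly within $C\delta$ of a trigonometric polynomial of order at most $K_j$. That polynomial has $L^1$ norm at most $C\delta$, so Lemma \ref{sample} gives
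$$
\sum_{n=0}^{3T_j}g(\theta+n\alpha)\le CT_j\delta .
$$
By \eqref{dom}, $\mu_\theta(U)\le C10^{6j}\delta$. This is at most $C\delta^{19/20}$, because $M\ge10^{840}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The H\"older continuity of $N$ follows from Lemma \ref{rotation}. Define
$$
\mathcal K_j=\{E\in\Sigma:\ j\text{ is parabolic and }p_j(E)>j/10\}.
$$
The number $p_j$ increases only at parabolic indices. So every $E\in\Sigma\setminus\limsup\mathcal K_j$ satisfies the hypothesis of Lemma \ref{bounded}. By Theorem \ref{gp} and the Borel--Cantelli lemma, it suffices to show that the outer $\mu_\theta$-measures of the sets $\mathcal K_j$ are summable.

Fix $0\le i_1<\dots<i_p=j$ with $p>j/10$. There are at most $2^j$ such lists. Consider the energies whose parabolic indices up to $j$ are exactly these. We count the possible sequences $m_{i_1},\dots,m_{i_p}$.

Since $|m_{i_1}|\le2K_{i_1-1}$ and $\tau\ge d$, there are at most $C\Lambda^{i_1}$ choices of $m_{i_1}$. Let $i<i'$ be consecutive in the list. Lemma \ref{rotation} gives $|\la m_{i'}-m_i,\alpha\ra|_\T\le32\gamma_i$, while $|m_{i'}|\le2K_{i'-1}$. By \eqref{sep}, once $m_i$ is given, the number of choices of $m_{i'}$ is at most
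$$
1+\frac{64\gamma_i}{100\gamma_{i'-1}}\le2\Lambda^{i'-i-1}.
$$
In total there are at most $C2^j\Lambda^{j-p}$ sequences.

For each value of $m_j$, Lemma \ref{rotation} confines $\rho(E)\in[0,\pi]$ to at most two intervals of length $16\gamma_j$. By Proposition \ref{push}, the outer measure of $\mathcal K_j$ is at most
$$
C4^j\Lambda^{9j/10}\gamma_j^{19/20}\le C\,(4\Lambda^{-1/20})^j .
$$
This is summable, and the theorem is proved. \qed

\section{Optimality: singular spectrum}\label{sec5}
The notation of this section is independent of Sections 3 and 4. We work on $\T$ with a frequency $\omega\notin2\pi\mathbb Q$, and write $f^\pm=f(\cdot\pm\omega)$.

Suppose that a continuous potential has positive Lyapunov exponent on an open interval meeting the spectrum. By the Ishii--Pastur theorem, that interval carries no absolutely continuous spectrum for almost every phase. By Last and Simon \cite{LS}, the absolutely continuous spectrum does not depend on the phase. So the operator has a nontrivial singular part at every phase.

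For a real analytic function $\psi$ on $\T$, put
$$
u=e^\psi,\qquad v_\psi=2-\frac{u^++u^-}u .
$$
Then $u_n=u(x+n\omega)$ is a positive solution of $H_{v_\psi,\omega,x}u=2u$.

\begin{Proposition}\label{peak}
Let $r\ge1$ and $\ell\ge\ell_0(r)$ be integers. Suppose that $\psi$ is holomorphic on the strip $|\Im z|\le1/\ell$, and that
\begin{enumerate}
\item[(a)] $|\psi'|\le\ell^2$ and $|\psi^+-\psi|\le1$ on this strip;
\item[(b)] for each real $x$, the oscillation of $\psi(x+n\omega)$ over $0\le n<\ell$ is at least $(4r+4)\ln\ell$.
\end{enumerate}
Then there is a real analytic $w$ with $\|w\|_{C^r}\le\ell^{-2}$ such that the potential $v_\psi+w$ has positive Lyapunov exponent on a neighborhood of the top of its spectrum.
\end{Proposition}

\begin{proof}
In this proof $c$ and $C$ are absolute. We may assume that $\max\psi=\psi(0)=0$. Put
$$
b=\ell^{-4r-3},\qquad h=\ell^{-4},\qquad y=\ell^{-3},\qquad w(z)=b\,\frac{\cosh h-1}{\cosh h-\cos z}.
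$$
We have $|\cosh h-\cos z|\ge\frac12|h^2-(\Im z)^2|$. Cauchy's estimate on $|\Im z|\le h/2$ gives $\|w\|_{C^r}\le C(r)bh^{-r}\le\ell^{-2}$. On the line $\Im z=y$ we get $|w|\le Cb\ell^{-2}$.

\textbf{The top of the spectrum.} For real finitely supported $f$,
$$
\la uf,(2-H_{v_\psi,\omega,0})uf\ra=\sum_nu_nu_{n+1}(f_{n+1}-f_n)^2 .
$$
So the spectrum $\Sigma$ of $v_\psi+w$ satisfies $\max\Sigma\le2+b$. By (b), there are integers $-\ell<n_-<0<n_+<\ell$ with $u_{n_\pm}\le b/\ell$. Testing with the indicator $f$ of $(n_-,n_+)$ gives
$$
\max\Sigma\ge2+\frac{b-2b/\ell}{2\ell}\ge2+\frac b{4\ell}.
$$
It therefore suffices to treat $E=2+\eta$ with $b/(8\ell)<\eta<1$. Let $L(t)$ be the Lyapunov exponent of $S_E^{v_\psi+w}(\cdot+it)$.

\textbf{Growth on the line $\Im z=y$.} Now evaluate $u_n$ and $w_n$ at $x+iy+n\omega$. Write a solution as $u_nf_n$, and put $J_n=u_{n-1}u_n(f_n-f_{n-1})$. The eigenvalue equation becomes
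$$
J_{n+1}=J_n+m_nf_n,\qquad f_{n+1}=f_n+\varrho_nJ_{n+1},
$$
where $m_n=(\eta-w_n)u_n^2$ and $\varrho_n=1/(u_nu_{n+1})$.

We have $|w_n|\le C\eta/\ell$ and $|\psi(x+iy)-\psi(x)|\le1/\ell$. So $m_n$ and $\varrho_n$ have arguments $O(1/\ell)$. Hence $\mathcal Q_n=\Re(J_n\bar f_n)$ satisfies
$$
\mathcal Q_{n+1}-\mathcal Q_n=\Re m_n|f_n|^2+\Re\varrho_n|J_{n+1}|^2\ge\tfrac12\big(|m_n||f_n|^2+|\varrho_n||J_{n+1}|^2\big).
$$

Let $M_n=\sum_{0\le i<n}|m_i|$ and $R_n=\sum_{0\le i<n}|\varrho_i|$. By (a), $M_1R_1\le C$ and $M_{n+1}R_{n+1}\le CM_nR_n$. By (b), $M_\ell R_\ell\ge c\eta\ell^{8r+8}\ge1$. So there is $n\le\ell$ for which $M=M_n$ and $R=R_n$ satisfy $1\le MR\le C$.

Put $X=2(\mathcal Q_n-\mathcal Q_0)$. Then $\min_{i<n}|f_i|^2\le X/M$ and $\min_{i<n}|J_{i+1}|^2\le X/R$. By Cauchy--Schwarz, $|f_i-f_0|^2\le RX$ and $|J_{i+1}-J_0|^2\le MX$ for $0\le i<n$. Therefore
$$
\mathcal Q_0\le|f_0J_0|\le X\,\frac{(1+\sqrt{MR})^2}{\sqrt{MR}}\le CX .
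$$
Thus $\mathcal Q_\ell\ge\mathcal Q_n\ge(1+c)\mathcal Q_0$, for every $x$. Iterating from $f_0=J_0=1$ gives $L(y)\ge c/\ell$.

\textbf{Return to the real line.} The cocycle $(\cosh h-\cos z)S_E^{v_\psi+w}(z)$ is holomorphic and bounded by $C$ on $|\Im z|\le1/\ell$. By subharmonicity, its Lyapunov exponent $\tilde L(t)$ on the line $\Im z=t$ is convex in $t$. By Jensen's formula,
$$
\tilde L(0)=L(0)+h-\ln2,\qquad\tilde L(y)=L(y)+y-\ln2 .
$$
Since $\tilde L(0)\ge-\ln2$ and $\tilde L(1/\ell)\le C$, convexity gives $\tilde L(y)-\tilde L(0)\le C\ell y$. Hence $L(0)\ge c/\ell-C/\ell^2>0$.
\end{proof}

\subsection{Proof of Theorem \ref{counter}}
Let $r=\lceil k\rceil$. Take $q\in\Z^d$ from a sequence realizing the lower limit. Choose its sign so that $\la q,\alpha\ra\equiv\omega\pmod{2\pi}$, where $\omega=|\la q,\alpha\ra|_\T$. Put
$$
\ell=\lceil7/\omega\rceil,\qquad\lambda=(4r+4)\ln\ell,\qquad\psi(x)=\lambda\cos x .
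$$
For small $\omega$, conditions (a) and (b) of Proposition \ref{peak} hold. Let $w$ be the function it provides.

On $|\Im z|\le1$ we have $\psi^\pm-\psi=O(\lambda\omega)$ and $\psi^++\psi^--2\psi=O(\lambda\omega^2)$. So $v_\psi=O(\lambda^2\omega^2)$ there. The potential $V(\theta)=(v_\psi+w)(\la q,\theta\ra)$ therefore satisfies
$$
\|V\|_{C^k}+\|V\|_{W^k}\le C|q|^k\|v_\psi+w\|_{C^r}\le C|q|^k\omega^2\ln^2(1/\omega),
$$
with $C=C(k,d)$. The right side tends to $0$ along the sequence. Since $H_{V,\alpha,\theta}=H_{v_\psi+w,\omega,\la q,\theta\ra}$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{class}}
The spaces claimed to be sufficient embed continuously in $W^{2\tau}$, so Theorem \ref{main} applies to them.

For the converse we first choose a frequency. If $\tau=d$, take any $\alpha\in\bigcup_\kappa\DC(\kappa,d)$. For example, let $1,\alpha_1/2\pi,\dots,\alpha_d/2\pi$ be a basis of a real number field. By Dirichlet's theorem, $|\la n,\alpha\ra|_\T\le C|n|^{-d}$ for infinitely many $n$.

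If $\tau>d$, define $\alpha_1/2\pi$ by its continued fraction, letting the partial quotient after each denominator $q$ be $\lceil q^{\tau-1}\rceil$. Then the next denominator is comparable with $q^\tau$, we have $|q\alpha_1|_\T\asymp q^{-\tau}$, and $\alpha_1$ is Diophantine of exponent $\tau$. By the Borel--Cantelli lemma, $\alpha\in\bigcup_\kappa\DC(\kappa,\tau)$ for almost every $(\alpha_2,\dots,\alpha_d)$.

In both cases Theorem \ref{counter} applies to every $k<2\tau$. It remains to treat $C^k$ with $k=2\tau\notin\N$, which forces $\tau>d$. We use potentials depending only on $\theta_1$, and put $\omega=\alpha_1$. The idea is to increase the effective mass
$$
\mathfrak m(\psi)=\int u^2\cdot\int\frac1{uu^+}\ \ge\ 1
$$
over many scales, until a small potential can produce the oscillation required in Proposition \ref{peak}.

Let $r=\lceil k\rceil$, $C_*=(4r+4)\tau$ and $0<\delta<1$. Select denominators $q_0<q_1<\cdots$ with
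$$
q_{j-1}^\Theta\le q_j\le q_{j-1}^{2\tau\Theta}.
$$
Here $\Theta$ is large, and $q_0$ is large in terms of $\Theta$ and $\delta$. Below, constants depend only on $\omega$ and $\tau$. Let $\beta_j\equiv q_j\omega\pmod{2\pi}$, with $|\beta_j|\asymp q_j^{-\tau}$.

Start with $\psi_0=0$. Given $\psi_{j-1}$, let $\lambda_j$ be the largest number such that
$$
\lambda_j\le C_*\ln q_j\qquad\text{and}\qquad\lambda_j+\lambda_j^2\le\delta\,\mathfrak m(\psi_{j-1}).
$$
Note that $\lambda_j\ge\delta/2$.

\begin{Claim}
There is a real analytic $\psi_j$ such that, on $|\Im z|\le1/q_j$,
\begin{equation}\label{inc}
|\psi_j-\psi_{j-1}-\lambda_j\cos q_jz|\le q_j^{-1/2},\qquad|v_{\psi_j}-v_{\psi_{j-1}}|\le C\delta q_j^{-k},
\end{equation}
and such that $\mathfrak m(\psi_j)\ge(1+\lambda_j^2)\,\mathfrak m(\psi_{j-1})$.
\end{Claim}

\begin{proof}
Write $q,\beta,\lambda$ for $q_j,\beta_j,\lambda_j$. Let $u=e^{\psi_{j-1}}$, $\mathfrak m=\mathfrak m(\psi_{j-1})$, $\varrho=1/(uu^+)$ and $\bar\varrho=\int\varrho$. By induction, $|\psi_{j-1}|\le C\ln q_{j-1}$ on $|\Im z|\le1/q_{j-1}$. Solve successively
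$$
\chi_1^+-\chi_1=\frac\varrho{\bar\varrho}-1,\qquad\xi-\xi^-=\frac{u^2}{\mathfrak m}-\frac1{\bar\varrho},\qquad\chi_2^+-\chi_2=\varrho\xi-\frac12-\chi_1^+ .
$$
The first two right sides have mean zero. We choose the additive constant in $\xi$ so that the third does too, and we take $\chi_1,\chi_2$ of mean zero. By the Diophantine condition and Cauchy's estimate, $u^{\pm1},u',\chi_1,\chi_2$ are bounded by $q_{j-1}^C$ on $|\Im z|\le1/(2q_{j-1})$. We take $\Theta$ and $q_0$ so large that the errors below, which are of size $|\beta|q_{j-1}^C\ln^3q$, are at most $q^{-2/3}$.

Fix $z$ with $|\Im z|\le1/q$, and write $u_n=u(z+n\omega)$. For a sequence $X$ put
$$
\mathcal LX=u_0u_1(X_1-X_0)-u_{-1}u_0(X_0-X_{-1}).
$$
Consider the sequences
$$
X_n=n+\chi_1(z+n\omega),\qquad\tilde X_n=\tfrac12n^2+n\chi_1(z+n\omega)+\chi_2(z+n\omega).
$$
The three equations give
$$
u_nu_{n+1}(X_{n+1}-X_n)=\frac1{\bar\varrho},\qquad u_nu_{n+1}(\tilde X_{n+1}-\tilde X_n)=\frac n{\bar\varrho}+\xi(z+n\omega).
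$$
Hence $\mathcal LX=0$ and $\mathcal L\tilde X=u_0^2/\mathfrak m$.

Let $\Phi(t)=e^{\lambda\cos t}$, and define
$$
\phi(z)=\Phi(qz)+\beta\chi_1(z)\Phi'(qz)+\beta^2\chi_2(z)\Phi''(qz).
$$
For $l\le3$ and $|\Im t|\le1$ we have $|\Phi^{(l)}|\le C(1+\lambda)^l|\Phi|$. So $\phi=\Phi(qz)(1+O(q^{-2/3}))$, and $\psi_j=\psi_{j-1}+\ln\phi$ satisfies the first bound in \eqref{inc}.

For $|n|\le1$, Taylor's formula at $qz$ gives
$$
\phi_n:=\phi(z+n\omega)=\Phi+\beta\Phi'X_n+\beta^2\Phi''\tilde X_n+O\big(|\beta|^3q_{j-1}^C(\ln q)^3|\Phi|\big).
$$
Consequently
$$
v_{\psi_j}-v_{\psi_{j-1}}=-\frac{\mathcal L\phi}{u_0^2\phi_0}=-\beta^2\Big(\frac{\Phi''}{\mathfrak m\Phi}+O(q^{-1/2})\Big).
$$
Since $|\Phi''/\Phi|\le C(\lambda+\lambda^2)\le C\delta\mathfrak m$, the second bound in \eqref{inc} follows.

On a real interval of length $2\pi/q$, the functions $u$ and $\varrho$ vary by a factor $1+O(q^{-1/2})$. Also $\phi^+/\phi=1+O(q^{-1/2})$. Hence
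$$
\mathfrak m(\psi_j)=\big(1+O(q^{-1/2})\big)\,\mathfrak m\int\Phi^2\int\Phi^{-2}.
$$
As $\int\Phi^{\pm2}\ge1+\lambda^2$ and $\lambda\ge\delta/2$, the last assertion holds for large $q_0$.
\end{proof}

We next show that $\lambda_j=C_*\ln q_j$ for some $j$. If not, then $\lambda_j+\lambda_j^2=\delta\,\mathfrak m(\psi_{j-1})$ for all $j$. By the claim, $\mathfrak m(\psi_j)\to\infty$. So $\lambda_j\to\infty$, and by the claim again $\mathfrak m(\psi_j)$ grows faster than any exponential in $j$. This contradicts $\lambda_j\le C_*(2\tau\Theta)^j\ln q_0$.

Fix such a $j$, and let $\psi=\psi_j$ and $\ell=\lceil7/|\beta_j|\rceil\asymp q_j^\tau$. On $|\Im z|\le1/\ell$, \eqref{inc} gives
$$
|\psi'|\le Cq_j\ln q_j\le\ell^2,\qquad|\psi^+-\psi|\le\sum_{1\le i\le j}\big(C\lambda_i|\beta_i|+2q_i^{-1/2}\big)\le1 .
$$
On $\R$ we have $|\psi-\lambda_j\cos q_jx|\le C\ln q_{j-1}\le\ln q_j$. So the oscillation in (b) is at least $(1.9\,C_*-2)\ln q_j\ge(4r+4)\ln\ell$. Thus Proposition \ref{peak} applies, and provides $w$.

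Finally, $v_\psi$ is the sum of the increments in \eqref{inc}. Let $p=\lfloor k\rfloor$, so that $0<k-p<1$. Cauchy's estimate and the lacunarity of the $q_i$ give $\|v_\psi\|_{C^p}\le C\delta$ and
$$
|v_\psi^{(p)}(x)-v_\psi^{(p)}(x')|\le C\delta\sum_iq_i^{p-k}\min\{1,q_i|x-x'|\}\le C\delta|x-x'|^{k-p}.
$$
Hence $\|v_\psi+w\|_{C^k}\le C\delta$. This potential has a nontrivial singular part at every phase, and $\delta$ is arbitrary. \qed

\end{document}
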